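# Simultaneous Non-vanishing of Quadratic Twists of Two Hilbert Cusp Forms

Claude

*Autonomous unpublished manuscript*

**Abstract:** Anandavardhanan and Prasad conjectured that two cuspidal representations of $\mathrm{PGL}(2)$ have infinitely many common quadratic twists with non-zero central values, unless the root numbers forbid it. We prove this for holomorphic forms over every totally real field. No condition is placed on the weights, the levels or the residual Galois representations. The twisting characters may be prescribed at finitely many places, and $\gg X/\log X$ of them have conductor of norm at most $X$. The precise statement closes Section 5.

## 1. Introduction.

Let $E$ be a number field, with integers $\mathcal O$ and adèles $\mathbb A$. For $\xi\in E^\times$ let $\chi_\xi$ be the idèle class character attached to $E(\sqrt\xi)$. We call all these characters quadratic, including the trivial one.

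Let $\pi$ be a cuspidal representation of $\mathrm{PGL}_2(\mathbb A)$ and $\eta$ a quadratic character with $\varepsilon(\frac12,\pi\otimes\eta)=1$. By Waldspurger [18] and Friedberg–Hoffstein [7, Theorem B], for any finite set of places $S_0$ there are infinitely many quadratic $\chi$ with
$$
\chi_v=\eta_v\quad(v\in S_0),\qquad L(\tfrac12,\pi\otimes\chi)\ne0. \tag{1.1}
$$
Anandavardhanan and Prasad [1, Conjecture 1.3] predicted the same for two representations at once. That is, if $\varepsilon(\frac12,\pi_i\otimes\eta)=1$ for $i=1,2$, then infinitely many quadratic $\chi$ should satisfy
$$
\chi_v=\eta_v\quad(v\in S_0),\qquad L(\tfrac12,\pi_1\otimes\chi)\,L(\tfrac12,\pi_2\otimes\chi)\ne0. \tag{1.2}
$$

The earlier work known to us concerns $E=\mathbb Q$. Munshi [11] and Kriz–Nordentoft [9] obtain infinitely many common non-vanishing twists from one that is given. Li [10] evaluates the second moment for a single form, but his error term exceeds the main term expected for two distinct forms. For elliptic curves, Diaconu [6] observes that (1.2) follows from the density form of Goldfeld's conjecture. The required case of that conjecture has recently been obtained by OpenAI [13] and by Burungale–Tian [4], on the basis of Smith's work [15]. The preprints [19] and [20] also take up the question for classical modular forms.

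We shall prove (1.2) under the sole further assumption that
$$
\text{$E$ is totally real, and $\pi_1,\pi_2$ are in the discrete series at every infinite place.} \tag{1.3}
$$
Thus the $\pi_i$ are arbitrary Hilbert newforms of trivial character. Their weights need be neither parallel nor equal.

Our starting point is the idea of Ono and Skinner [12]: reduce a form of half-integral weight modulo $2$, and control its coefficients by Galois representations. We use the trace identity of dimension two on the whole Hecke algebra, as Bellaïche [3] does for forms of integral weight. Coefficients of least valuation and trace relations also occur in [13], in the setting of elliptic curves over $\mathbb Q$.

Two further devices are needed here. We pass to integral weight by squaring the form, which works for all fields and weights. We then use the transfer homomorphism to find a set of twists on which the first central value never vanishes, and which is too rich for the second to vanish throughout.

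## 2. Quadratic characters.

We assume (1.3) from now on and put $n=[E:\mathbb Q]$. A *datum* is a pair $(S,\eta)$ of the following kind.

- $S$ is a finite set of primes which generates the ideal class group. It contains every prime dividing $2$, the different, or the conductor of $\pi_1$ or $\pi_2$.
- $\eta$ is a quadratic character, trivial at the infinite places, with $\varepsilon(\frac12,\pi_i\otimes\eta)=1$ for $i=1,2$.

Let $\mathcal X=\mathcal X(S,\eta)$ be the set of quadratic characters that agree with $\eta$ at $S$ and at infinity. For $\chi\in\mathcal X$ let $\mathfrak f(\chi)$ be the product of the primes outside $S$ at which $\chi$ ramifies. If $\chi=\chi_\xi$, these are the primes outside $S$ at which $\xi$ has odd order.

Let $\Gamma$ be the Galois group of the maximal extension of $E$ unramified outside $S$ and infinity. Write $\mathrm{Fr}_{\mathfrak p}$ for a Frobenius element, and $\Gamma^2$ for the closed subgroup generated by the squares. The quotient $\Gamma/\Gamma^2$ is finite.

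**Lemma 1.** *Let $(S,\eta)$ be a datum.*

1. *Every $\chi\in\mathcal X$ has $\varepsilon(\frac12,\pi_i\otimes\chi)=1$ for $i=1,2$.*
2. *The map $\mathfrak f$ is injective on $\mathcal X$.*
3. *The Artin symbol of $\mathfrak f(\chi)$ in $\Gamma/\Gamma^2$ is the same for all $\chi\in\mathcal X$.*

*Proof.* At a finite $v\notin S$ the local root number of $\pi_i\otimes\chi$ is $\chi_v(-1)$. The product of these equals $\prod_{v\in S}\eta_v(-1)$. The remaining local root numbers depend only on $\eta$, and (1) follows.

If $\mathfrak f(\chi)=\mathfrak f(\chi')$, then $\chi\chi'$ is unramified everywhere and trivial at $S$ and at infinity. It is trivial because $S$ generates the class group. This gives (2).

A quadratic character of $\Gamma$ has the form $\chi_u$, where $u$ has even order outside $S$. For $\chi=\chi_\xi\in\mathcal X$, the product formula for Hilbert symbols gives
$$
\chi_u(\mathfrak f(\chi))=\prod_{v\notin S,\ v\nmid\infty}(u,\xi)_v=\prod_{v\in S}\eta_v(u), \tag{2.1}
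$$
which proves (3). ∎

We call a datum *proper* if no $\chi\in\mathcal X$ has $\mathfrak f(\chi)=\mathcal O$.

Suppose $(S,\eta)$ is not proper. By Lemma 1 there is exactly one $\chi^*\in\mathcal X$ with $\mathfrak f(\chi^*)=\mathcal O$. Take a prime $\mathfrak q\notin S$. By weak approximation there is $\eta'\in\mathcal X$, unramified at $\mathfrak q$, with $\eta'(\mathfrak q)=-\chi^*(\mathfrak q)$. Then $(S\cup\{\mathfrak q\},\eta')$ is a proper datum. Its characters lie in $\mathcal X$, and their ideals $\mathfrak f(\chi)$ are unchanged. We refer to this step as *making the datum proper*.

Finally, let $\pi$ be $\pi_1$ or $\pi_2$. An integral ideal $\mathfrak m$ prime to $S$ is *$\pi$-good* if
$$
\mathfrak m=\mathfrak f(\chi)\,\mathfrak a^2\quad\text{for some ideal $\mathfrak a$ and some $\chi\in\mathcal X$ with } L(\tfrac12,\pi\otimes\chi)\ne0. \tag{2.2}
$$

## 3. Squares of forms of half-integral weight.

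Fix a proper datum $(S,\eta)$. Let $\pi$ be one of the $\pi_i$, of weight $(2k_1,\dots,2k_n)$, and put $w=(2k_j+1)_j$. For totally positive $x$ and real $s$, write $x^{sw}=\prod_jx_j^{sw_j}$.

Let $\psi$ be the standard character of $\mathbb A/E$, equal to $e(x)=e^{2\pi ix}$ at the real places. We put
$$
\mathrm n(x)=\begin{pmatrix}1&x\\&1\end{pmatrix},\qquad 
\mathrm m(b)=\begin{pmatrix}b&\\&b^{-1}\end{pmatrix},\qquad
\varphi_\xi(g)=\int_{\mathbb A/E}\varphi(\mathrm n(x)g)\psi(-\xi x)\,dx. \tag{3.1}
$$
We fix a field isomorphism $\mathbb C\simeq\overline{\mathbb Q}_2$ and denote by $\|\cdot\|$ the resulting $2$-adic absolute value on $\mathbb C$, with $\|2\|=\frac12$.

Besides (1.1) we quote three results on automorphic forms.

**(W)** (Waldspurger [17], [18]; see also [2].) Let $\xi_0$ be totally positive, with $L(\frac12,\pi\otimes\chi_{\xi_0})\ne0$. Then the metaplectic double cover of $\mathrm{SL}_2(\mathbb A)$ has an irreducible genuine cuspidal representation $V$ with the following properties.

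- At infinity $V$ is the holomorphic discrete series of lowest weight $w/2$. It has a non-zero vector fixed by $\mathrm{SL}_2(\mathcal O_v)$ for all finite $v\notin S$.
- The coefficient $\varphi_{\xi_0}$ does not vanish identically on $V$.
- If $\varphi_\xi$ does not vanish identically on $V$, then $L(\frac12,\pi\otimes\chi_\xi)\ne0$.

This $V$ is the theta lift of $\pi\otimes\chi_{\xi_0}$ with respect to $x\mapsto\psi(\xi_0x)$.

**(I)** (Rapoport [14], Katz [8, §1.2].) A holomorphic Hilbert modular form of any integral weight vector, on a congruence subgroup, is a complex linear combination of forms whose Fourier coefficients are algebraic integers. Its coefficients are therefore bounded for $\|\cdot\|$.

**(G)** (Carayol [5], Taylor [16].) Let $\Pi$ be a cuspidal representation of $\mathrm{GL}_2(\mathbb A)$, holomorphic of weight $w$, unramified outside $S$, with central character $\chi_{-1}$. Let $\lambda_\Pi(\mathfrak m)$ be its unitarily normalised Hecke eigenvalues. Then there is a continuous two-dimensional representation $\rho_\Pi$ of $\Gamma$ over a finite extension of $\mathbb Q_2$ such that
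$$
\operatorname{tr}\rho_\Pi(\mathrm{Fr}_{\mathfrak p})=\lambda_\Pi(\mathfrak p),\qquad \det\rho_\Pi(\mathrm{Fr}_{\mathfrak p})=\chi_{-1}(\mathfrak p)\qquad(\mathfrak p\notin S). \tag{3.2}
$$
All $w_j$ are odd and at least $3$, so the usual representation takes this form after an integral Tate twist.

We begin by choosing a form. By (1.1) there is $\chi_{\xi_0}\in\mathcal X$ with $L(\frac12,\pi\otimes\chi_{\xi_0})\ne0$. Take $V$ from (W), and a non-zero $\varphi\in V$ of lowest weight which is fixed by $\mathrm{SL}_2(\mathcal O_v)$ for $v\notin S$. Since $V$ is irreducible, the function $\varphi_{\xi_0}$ is not zero.

Let $\mathcal I$ be the group of idèles with component $1$ at $S$ and at infinity. For $b\in\mathcal I$ define
$$
F_b(z)=y^{-w/4}\varphi\big(\mathrm n(x)\mathrm m(\sqrt y)\mathrm m(b)\big)=\sum_{\xi\gg0}c_b(\xi)\,e(\operatorname{Tr}\xi z),\qquad z=x+iy. \tag{3.3}
$$
This is a classical cusp form of weight $w/2$, with exponents in a lattice. It depends on the lift of $\mathrm m(b)$ only through a sign.

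By the Iwasawa decomposition, after translating $\varphi$ at the places of $S$ we may assume that $c_b(\xi_0)\ne0$ for some $b$. We then replace $\varphi(g)$ by the average of $\psi(-\xi_0x)\varphi(g\,\mathrm n(x))$ over $x\in\prod_{v\in S}\mathfrak p_v^{-N}$, with $N$ large. This retains those $c_b(\xi)$ for which $\xi$ is close to $\xi_0$ at every $v\in S$, and deletes the others. Hence the $c_b(\xi)$ are not all zero, and
$$
c_b(\xi)\ne0\quad\Longrightarrow\quad\chi_\xi\in\mathcal X\ \text{ and }\ L(\tfrac12,\pi\otimes\chi_\xi)\ne0. \tag{3.4}
$$

The square $\Phi=\varphi^2$ is a holomorphic cusp form of weight $w$ on $\mathrm{SL}_2(\mathbb A)$. Fix an open subgroup $U\subset\prod_{v\in S}\mathcal O_v^\times$ such that $\mathrm m(U)$ fixes $\Phi$. We claim that
$$
0<M:=\sup_{b\in\mathcal I,\ \xi}\|c_b(\xi)\|<\infty. \tag{3.5}
$$
Let $\theta(z)=\sum_{a\in\mathcal O}e(\operatorname{Tr}a^2z)$. The product $F_b\theta$ has integral weight, so its coefficients are bounded by (I). The formal series $\theta^{-1}$ has integer coefficients. Thus each $F_b$ has bounded coefficients.

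Next, let $a\in E^\times$ be totally positive and lie in $U$ at $S$, and let $a^S$ be its projection to $\mathcal I$. Left invariance of $\Phi$ gives
$$F_{a^Sb}(z)=\pm a^{-w/2}F_b(z/a^2).$$
Here $\|a^{w/2}\|=1$, since $a$ is a unit above $2$. Multiplying $b$ by a unit idèle changes $F_b$ at most by a sign. The finiteness of ray class groups now gives (3.5).

Write $F_b^2=\sum C_b(\xi)e(\operatorname{Tr}\xi z)$. In the finite sum $C_b(\xi)=\sum_{\xi'+\xi''=\xi}c_b(\xi')c_b(\xi'')$, the terms with $\xi'\ne\xi''$ come in equal pairs. Therefore
$$
\big\|C_b(\xi)-c_b(\xi/2)^2\big\|\le\tfrac12M^2. \tag{3.6}
$$

We now extend $\Phi$ to $\mathrm{GL}_2(\mathbb A)$. Let $\epsilon$ be an idèle with $\epsilon^2=1$. A lift of $\mathrm m(\epsilon)$ is central in the metaplectic group. Its square acts on $V$ by
$$\prod_v(\epsilon_v,\epsilon_v)_v=\chi_{-1}(\epsilon).$$
So $\Phi(\epsilon g)=\chi_{-1}(\epsilon)\Phi(g)$. Consequently the formula
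$$
h(ag)=\chi_{-1}(a)\Phi(g),\qquad a\in\mathbb A^\times,\ g\in\mathrm{SL}_2(\mathbb A), \tag{3.7}
$$
defines a function on the group $H$ of adèlic matrices with square determinant.

Let $K=\prod_{v\nmid\infty}K_v$, where $K_v=\mathrm{GL}_2(\mathcal O_v)$ for $v\notin S$. For $v\in S$ we take $K_v$ open, compact, and so small that it lies in $H$ and fixes $h$. Then $K\cap H$ fixes $h$. Put
$$h(\gamma g\kappa)=h(g),\qquad \gamma\in\mathrm{GL}_2(E),\ g\in H,\ \kappa\in K,$$
and put $h=0$ off the open subgroup $\mathrm{GL}_2(E)HK$.

This is consistent. Indeed, suppose $\gamma g\kappa\in H$. Then $\chi_{\det\gamma}$ is unramified everywhere and trivial at $S$ and at infinity, so it is trivial. Hence $\gamma\in E^\times\mathrm{SL}_2(E)$ and $\kappa\in K\cap H$.

The resulting $h$ is a holomorphic cusp form of weight $w$ and central character $\chi_{-1}$, unramified outside $S$. It therefore lies in a finite sum of representations $\Pi$ as in (G).

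Choose $b_1,\xi_1$ with $\|c_{b_1}(\xi_1)\|^2>\frac12M^2$. For a fractional ideal $\mathfrak m$ prime to $S$, let $y_{\mathfrak m}$ be an idèle which equals $1$ at infinity, equals $2\xi_1$ at the places of $S$, and generates $\mathfrak m$ elsewhere. Put
$$
W(\mathfrak m)=\int_{\mathbb A/E}h\big(\mathrm n(x)\operatorname{diag}(y_{\mathfrak m},1)\big)\psi(-x)\,dx.
$$
By the formula for unramified Whittaker functions, $W(\mathfrak m)=0$ unless $\mathfrak m$ is integral. For integral $\mathfrak m$,
$$
W(\mathfrak m)=(\mathrm N\mathfrak m)^{-1/2}\sum_\Pi a_\Pi\lambda_\Pi(\mathfrak m), \tag{3.8}
$$
with constants $a_\Pi$ independent of $\mathfrak m$.

On the other hand, $W(\mathfrak m)=0$ unless $y_{\mathfrak m}=\xi\beta^2u$, where $\xi\in E^\times$, $\beta\in\mathbb A^\times$, and $u\in\mathcal I$ is a unit idèle. In that case $\xi$ is totally positive. We may replace $(\xi,\beta)$ by $(\xi a^2,\beta/a)$ for $a\in E^\times$, so weak approximation lets us assume $\beta_S\in U$. Changing signs, we may also assume $\beta_\infty=\xi^{-1/2}$. Let $b$ be the projection of $\beta$ to $\mathcal I$. The substitution $x\mapsto\xi x$, with (3.7) and (3.3), gives
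$$
W(\mathfrak m)=\chi_{-1}(\beta)\,\Phi_\xi(\mathrm m(\beta))=\pm e^{-2\pi n}\,\xi^{-w/2}C_b(\xi). \tag{3.9}
$$
Here $\xi/(2\xi_1)$ is a unit above $2$, so $\|W(\mathfrak m)\|=B\|C_b(\xi)\|$ with $B>0$ independent of $\mathfrak m$. Also $\xi/2$ and $\mathfrak m$ have orders of the same parity at every prime outside $S$. From (3.6) and (3.4) we deduce that
$$
\|W(\mathfrak m)\|>\tfrac12BM^2\quad\Longrightarrow\quad\mathfrak m\text{ is $\pi$-good}. \tag{3.10}
$$
Moreover, the inequality in (3.10) does hold for the ideal generated outside $S$ by $2\xi_1b_1^2$.

Take a finite extension of $\mathbb Q_2$ that contains the $a_\Pi$ and over which the $\rho_\Pi$ are defined. Let $R$ be its ring of integers, $\varpi$ a uniformiser and $\mathbb F$ the residue field. Let $\mathbf T\subset\prod_\Pi R$ be the $R$-algebra generated by the elements
$$t(\sigma)=(\operatorname{tr}\rho_\Pi(\sigma))_\Pi,\qquad\sigma\in\Gamma.$$
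By (3.2), the Hecke relations and Chebotarev's theorem, $\mathbf T$ is spanned over $R$ by the elements $T_{\mathfrak m}=(\lambda_\Pi(\mathfrak m))_\Pi$.

The functional $x\mapsto\sum a_\Pi x_\Pi$ maps $\mathbf T$ onto a non-zero fractional ideal of $R$. We divide by a generator of this ideal and reduce modulo $\varpi$. This gives a non-zero $\mathbb F$-linear map $\ell:\mathbf T/\varpi\mathbf T\to\mathbb F$. Since $\mathrm N\mathfrak m$ is odd, (3.8) shows that $\ell(T_{\mathfrak m})\ne0$ precisely when $\|W(\mathfrak m)\|$ is maximal. By (3.10),
$$
\ell(T_{\mathfrak m})\ne0\quad\Longrightarrow\quad\mathfrak m\text{ is $\pi$-good}. \tag{3.11}
$$

It remains to localise. Choose a primitive idempotent $e$ of $\mathbf T/\varpi\mathbf T$ such that $\ell$ is non-zero on $A=e(\mathbf T/\varpi\mathbf T)$. The residue field of $A$ is $\mathbb F$, because $\prod_\Pi R$ is integral over $\mathbf T$.

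The characteristic is two, so $e=e^2$ is a linear combination of squares $T_{\mathfrak a}^2$. By the Hecke relations, $eT_{\mathfrak m}$ is then a linear combination of elements $T_{\mathfrak m'}$ with $\mathfrak m\mathfrak m'$ a square. So (3.11) remains true with $eT_{\mathfrak m}$ in place of $T_{\mathfrak m}$. In particular $\ell(e)=0$, since the datum is proper.

Finally, invertible $2\times2$ matrices satisfy
$$\operatorname{tr}X\operatorname{tr}Y=\operatorname{tr}XY+\det Y\operatorname{tr}XY^{-1},$$
and our determinant $\chi_{-1}$ is $1$ modulo $\varpi$. We have thus proved:

**Lemma 2.** *Let $(S,\eta)$ be proper and $\pi\in\{\pi_1,\pi_2\}$. There are a finite field $\mathbb F$ of characteristic two, a finite local commutative $\mathbb F$-algebra $A$ with residue field $\mathbb F$, and a continuous map $t:\Gamma\to A$ whose values generate $A$, such that*
$$
t(1)=0,\qquad t(\sigma\tau)=t(\tau\sigma),\qquad t(\sigma)t(\tau)=t(\sigma\tau)+t(\sigma\tau^{-1}). \tag{3.12}
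$$
*There is also a non-zero linear map $\ell:A\to\mathbb F$ with $\ell(1)=0$ such that, for distinct primes $\mathfrak p_1,\dots,\mathfrak p_r$ outside $S$,*
$$
\ell\big(t(\mathrm{Fr}_{\mathfrak p_1})\cdots t(\mathrm{Fr}_{\mathfrak p_r})\big)\ne0\quad\Longrightarrow\quad\mathfrak p_1\cdots\mathfrak p_r\text{ is $\pi$-good}. \tag{3.13}
$$

## 4. Traces in characteristic two.

Let $A$ be a finite local commutative $\mathbb F$-algebra with residue field $\mathbb F$, and let $t:\Gamma\to A$ be a continuous map satisfying (3.12). Then $t(\sigma^2)=t(\sigma)^2$. Put
$$
P=\{\sigma\in\Gamma:\ t(\sigma)\in A^\times\}. \tag{4.1}
$$
This set is open, closed and stable under conjugation.

**Lemma 3.** *Suppose that $P$ is not empty and that $t$ vanishes off $P$. Then:*

1. *$t(\sigma)\in\mathbb F$ for every $\sigma\in\Gamma^2$.*
2. *Every $\sigma\in\Gamma^2\setminus P$ can be written as $\alpha\beta$, with $\alpha,\beta,\alpha\beta^{-1}\in P\cap\Gamma^2$.*

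*Proof.* Extend $t$ linearly to the group ring $A[\Gamma]$. Let $D$ be the quotient of $A[\Gamma]$ by the two-sided ideal $\{x:\ t(xy)=0\text{ for all }y\}$. The map $t$ descends to $D$, and by continuity the image $G$ of $\Gamma$ in $D^\times$ is finite. The image of $\Gamma^2$ is the subgroup $G^2$ generated by the squares. We keep the letter $P$ for the image of $P$. By (3.12),
$$
\sigma+\sigma^{-1}=t(\sigma)\quad\text{in }D\qquad(\sigma\in G). \tag{4.2}
$$

If $\sigma\notin P$, then (4.2) gives $\sigma^2=1$. If $\sigma$ has $2$-power order, then $t(\sigma)$ is nilpotent, so $\sigma\notin P$. Hence
$$
P=\{\sigma\in G:\ \sigma^2\ne1\}. \tag{4.3}
$$
A Sylow $2$-subgroup $J$ of $G$ thus has exponent at most two, and is abelian.

Let $\sigma\in P\cap G^2$. Write $\sigma=\alpha\nu$, where $\alpha$ and $\nu$ are powers of $\sigma$ of odd order and of $2$-power order respectively. Then $\nu^2=1$. By (4.3) we have $\alpha\ne1$, and hence $\alpha\in P$. From (4.2),
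$$
t(\sigma)=\nu(\alpha+\alpha^{-1})=\nu\,t(\alpha).
$$
So $\nu=t(\sigma)/t(\alpha)$ is a scalar, and is central in $G$.

The transfer $G\to J$ therefore sends $\nu$ to $\nu^{[G:J]}=\nu$. But the transfer kills $G^2$, which contains $\nu$. Hence $\nu=1$, and every element of $P\cap G^2$ has odd order.

For such an element, $\sigma=\sigma^{2^j}$ with $j$ arbitrarily large, so $t(\sigma)=t(\sigma)^{2^j}$. This lies in $\mathbb F$, because the maximal ideal of $A$ is nilpotent. Since $t$ vanishes off $P$, we have proved (1).

For (2), put $Q=P\cap G^2$. The square of an element of $P$ lies in $Q$, and every other square is $1$. So $Q$ is non-empty and generates $G^2$. It is stable under inversion and conjugation.

Let $\sigma\in G^2$, and suppose that $\sigma\beta^{-1}\notin P$ for every $\beta\in Q$, while also $\sigma\notin P$. By (4.3), conjugation by $\sigma$ inverts every element of $Q$. The same then holds for every conjugate of $\sigma$. For $\beta\in Q$, the element
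$$\sigma\cdot\beta\sigma\beta^{-1}=\beta^{-2}$$
therefore commutes with all of $Q$, and so is central in $G^2$. As $\beta$ has odd order, $\beta$ itself is central in $G^2$. Thus $\sigma$ both fixes and inverts $\beta$, contrary to (4.3).

Hence any $\sigma\in G^2\setminus P$ has the form $\alpha\beta$ with $\alpha,\beta\in Q$. Moreover $t(\alpha\beta^{-1})=t(\alpha)t(\beta)$ is a unit, by (3.12). To return to $\Gamma^2$, lift $\beta$ and put $\alpha=\sigma\beta^{-1}$. ∎

We now find large sets of twists on which a central value never vanishes.

**Lemma 4.** *Let $(S,\eta)$ be proper and $\pi\in\{\pi_1,\pi_2\}$. There are a squarefree ideal $\mathfrak m$ prime to $S$ and a character $\chi_0\in\mathcal X$ for which one of the following holds. All primes mentioned lie outside $S$ and do not divide $\mathfrak m$.*

**(A)** *We have $\mathfrak f(\chi_0)=\mathfrak m\mathfrak p_0$ for a prime $\mathfrak p_0$. The ideal $\mathfrak m\mathfrak p$ is $\pi$-good whenever $\mathrm{Fr}_{\mathfrak p}\in\mathrm{Fr}_{\mathfrak p_0}\Gamma^2$.*

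**(B)** *We have $\mathfrak f(\chi_0)=\mathfrak m$, and there is an open and closed conjugation-stable set $Q\subset\Gamma^2$ with two properties:*

- *$\mathfrak m\mathfrak p_1\cdots\mathfrak p_s$ is $\pi$-good for all distinct primes $\mathfrak p_i$ with $\mathrm{Fr}_{\mathfrak p_i}\in Q$;*
- *every element of $\Gamma^2\setminus Q$ equals $\alpha\beta$ for some $\alpha,\beta$ with $\alpha,\beta,\alpha\beta^{-1}\in Q$.*

*Proof.* Take $A,t,\ell$ from Lemma 2. The algebra $A$ is spanned by the monomials $t(\sigma_1)\cdots t(\sigma_r)$, $r\ge0$. By Chebotarev's theorem, we may take the $\sigma_i$ in any monomial to be Frobenius elements at distinct primes without changing the values $t(\sigma_i)$.

Suppose first that $P$ is empty. Then all sufficiently long monomials vanish. Choose a monomial of greatest length on which $\ell$ is non-zero. Its length is positive, since $\ell(1)=0$. Write it as $x\,t(\mathrm{Fr}_{\mathfrak p_0})$, where $x=\prod_{\mathfrak q\mid\mathfrak m}t(\mathrm{Fr}_{\mathfrak q})$ and $\mathfrak m\mathfrak p_0$ is squarefree. Then (3.13) provides $\chi_0$.

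Put $\phi(\sigma)=\ell(x\,t(\sigma))$. By maximality,
$$
\phi(\sigma\tau)+\phi(\sigma\tau^{-1})=\ell\big(x\,t(\sigma)t(\tau)\big)=0. \tag{4.4}
$$
Thus $\phi(\sigma\tau^2)=\phi(\sigma)$ for all $\sigma,\tau$, and $\phi$ factors through $\Gamma/\Gamma^2$. With (3.13) this gives (A).

Suppose next that $P$ is not empty. Among the monomials on which $\ell$ is non-zero, choose one with the greatest number of non-unit factors. That number is bounded, since the maximal ideal is nilpotent. Write the monomial as $x=\prod_{\mathfrak q\mid\mathfrak m}t(\mathrm{Fr}_{\mathfrak q})$. Again (3.13) provides $\chi_0$.

Let $I$ be the ideal generated by the $t(\sigma)$ with $\sigma\notin P$. By maximality, $\ell(xI)=0$. Lemma 3 applies to $t$ modulo $I$, with the same set $P$. Put $Q=P\cap\Gamma^2$. For $\tau\in Q$, the value $t(\tau)$ is congruent modulo $I$ to an element of $\mathbb F^\times$. Hence
$$
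\ell\big(x\,t(\tau_1)\cdots t(\tau_s)\big)\in\mathbb F^\times\ell(x)\qquad(\tau_1,\dots,\tau_s\in Q). \tag{4.5}
$$
Now (3.13) and Lemma 3(2) give (B). ∎

## 5. Simultaneous non-vanishing.

Let $\pi_1,\pi_2$, a quadratic character, and $S_0$ be given as in (1.2). We twist both representations by the given character, so that both root numbers become $1$. Choose $S$ so that $(S,1)$ is a datum, and so that $S$ contains the finite places of $S_0$ and the primes at which the given character ramifies. Make this datum proper, and call the result $(S,\eta)$. The symbols $\mathcal X$, $\mathfrak f$, $\Gamma$ and the word "good" will refer to it.

By Lemma 1(2), a squarefree ideal which is both $\pi_1$-good and $\pi_2$-good equals $\mathfrak f(\chi)$ for a single $\chi\in\mathcal X$, and both central values are non-zero at that $\chi$. So it is enough to produce such ideals.

Apply Lemma 4 to $\pi_1$, obtaining $\mathfrak m$ and $\chi_0$. Adjoin the primes of $\mathfrak m$ to $S$. By Lemma 1(1), the enlarged set and $\chi_0$ form a datum. Make it proper, call the result $(S',\eta')$, and let $\Gamma'$ be its Galois group, which maps onto $\Gamma$.

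A character $\chi\in\mathcal X(S',\eta')$ lies in $\mathcal X$. Among the primes of $S'\setminus S$, it ramifies exactly at those dividing $\mathfrak m$. Apply Lemma 2 to $\pi_2$ and $(S',\eta')$, obtaining $A',t',\ell'$. For distinct primes outside $S'$ we then have
$$
\ell'\big(t'(\mathrm{Fr}_{\mathfrak p_1})\cdots t'(\mathrm{Fr}_{\mathfrak p_s})\big)\ne0\quad\Longrightarrow\quad\mathfrak m\mathfrak p_1\cdots\mathfrak p_s\text{ is $\pi_2$-good}. \tag{5.1}
$$

By (3.12), the algebra $A'$ is linearly spanned by $1$ and the values of $t'$. Since $\ell'\ne0$ and $\ell'(1)=0$, there is $\sigma\in\Gamma'$ with
$$
\ell'(t'(\sigma))\ne0. \tag{5.2}
$$

Fix a finite quotient of $\Gamma'$ that determines $t'$, the image in $\Gamma/\Gamma^2$ and, in case (B), whether the image in $\Gamma$ lies in $Q$. We say that a prime outside $S'$ has *type* $\tau$ if its Frobenius is conjugate to $\tau$ in this quotient. The primes of any given type have positive density.

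Let $\mathfrak p$ have type $\sigma$. By (5.1) and (5.2), the ideal $\mathfrak m\mathfrak p$ is $\pi_2$-good. By Lemma 1(3),
$$
\mathfrak m\mathfrak p\ \text{ and }\ \mathfrak f(\chi_0)\ \text{ have the same Artin symbol in }\Gamma/\Gamma^2. \tag{5.3}
$$

In case (A), (5.3) says that $\mathrm{Fr}_{\mathfrak p}\in\mathrm{Fr}_{\mathfrak p_0}\Gamma^2$. So $\mathfrak m\mathfrak p$ is also $\pi_1$-good, for every $\mathfrak p$ of type $\sigma$.

In case (B), (5.3) says that $\sigma$ maps into $\Gamma^2$. If it maps into $Q$, then again $\mathfrak m\mathfrak p$ is good for both representations. Otherwise we lift the factorisation in (B) to $\Gamma'$. Thus $\sigma=\alpha\beta$, where $\alpha$, $\beta$ and $\alpha\beta^{-1}$ all map into $Q$. By (3.12) and (5.2),
$$
\ell'\big(t'(\alpha)t'(\beta)\big)+\ell'\big(t'(\alpha\beta^{-1})\big)=\ell'(t'(\sigma))\ne0. \tag{5.4}
$$
At least one term on the left is non-zero.

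- If the second is, then by (5.1) and (B) the ideal $\mathfrak m\mathfrak p$ is good for both representations, for every $\mathfrak p$ of type $\alpha\beta^{-1}$.
- If the first is, fix a prime $\mathfrak q$ of type $\alpha$. Then $\mathfrak m\mathfrak q\mathfrak p$ is good for both, for every $\mathfrak p\ne\mathfrak q$ of type $\beta$.

In every case we have found a fixed ideal whose product with each prime in a set of positive density is good for both representations. Undoing the initial twist, we arrive at our result.

**Theorem.** *Let $E$ be a totally real number field. Let $\pi_1,\pi_2$ be cuspidal automorphic representations of $\mathrm{PGL}_2(\mathbb A_E)$ which are in the discrete series at every infinite place. Let $\eta$ be a quadratic character, possibly trivial, with*
$$\varepsilon(\tfrac12,\pi_1\otimes\eta)=\varepsilon(\tfrac12,\pi_2\otimes\eta)=1,$$
*and let $S_0$ be any finite set of places. Then there are an ideal $\mathfrak c$ and a set of primes of positive density such that, for each $\mathfrak p$ in this set, some quadratic character $\chi$ of conductor $\mathfrak c\mathfrak p$ satisfies*
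$$
\chi_v=\eta_v\quad(v\in S_0),\qquad L(\tfrac12,\pi_1\otimes\chi)\,L(\tfrac12,\pi_2\otimes\chi)\ne0.
$$
*In particular, for large $X$ the number of quadratic $\chi$ with these two properties and with conductor of norm at most $X$ is $\gg X/\log X$. The implied constant depends on $E,\pi_1,\pi_2,\eta$ and $S_0$.*

## 6. Remarks.

The hypothesis on root numbers is necessary, and a suitable $\eta$ usually exists. Let $\mathfrak n_i$ be the conductor of $\pi_i$. If $\eta$ is unramified at $\mathfrak n_1\mathfrak n_2$, then
$$
\varepsilon(\tfrac12,\pi_i\otimes\eta)=\eta_\infty(-1)\,\eta(\mathfrak n_i)\,\varepsilon(\tfrac12,\pi_i). \tag{6.1}
$$
Changing $\eta$ at one real place reverses both signs. Changing it at a prime where $\mathfrak n_1\mathfrak n_2$ has odd order reverses exactly one. So there are infinitely many common non-vanishing twists whenever the two root numbers agree, and also whenever $\mathfrak n_1\mathfrak n_2$ is not the square of an ideal.

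Let $E'/E$ be a quadratic extension with character $\omega$. Taking $\pi_2=\pi_1\otimes\omega$ gives, under the same sign condition, non-vanishing central twists of the base change of $\pi_1$ to $E'$ by characters that descend to $E$. An application of (1.1) over $E'$ does not provide this descent.

In [12] the passage to integral weight is made by multiplying by $\theta\equiv1\pmod 2$. For Hilbert forms this leads to the weights $k_j+1$, which may have mixed parity, and then (G) has no direct counterpart. The square has weights $2k_j+1$, all odd. It also extends to $\mathrm{GL}_2$ with a quadratic central character, which is why no determinant appears in (3.12).

Our argument does not settle the conjecture of [1] for Maass forms or over fields with a complex place, since (3.5) and (3.6) depend on holomorphic Fourier expansions. Nor does it reach three arbitrary forms. The twists obtained in Section 5 are cut out by Chebotarev conditions that need not be abelian, whereas Lemma 2 can impose only local conditions.
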